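\documentclass[leqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}

\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\ee}{{\mathrm e}}
\newcommand{\sB}{{\mathcal B}}
\newcommand{\sD}{{\mathcal D}}
\newcommand{\sE}{{\mathcal E}}
\newcommand{\sN}{{\mathcal N}}
\newcommand{\sP}{{\mathcal P}}
\newcommand{\sT}{{\mathcal T}}

\begin{document}
\title{Products of Three Shifted Primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A shifted prime is an integer $p+1$ with $p$ prime. Schinzel and
Sierpi\'nski conjectured that every positive rational is a quotient of two
shifted primes, and Elliott conjectured that a bounded number of factors
will always do. Three factors are proved to suffice: every positive rational
equals $(p+1)(q+1)/(s+1)$ for infinitely many triples of primes. Almost all
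integers, and almost all rationals, are shown to need only two. The same
results hold for $p-1$.
\end{abstract}

\maketitle

\section{Introduction}

The shifted prime problem asks which rationals can be built, by
multiplication and division, from the numbers
$$
p+1 = 3,\ 4,\ 6,\ 8,\ 12,\ 14,\ \dots \qquad (p \mbox{ prime}),
$$
and how many factors are needed. The strongest possible answer was proposed
in 1958 by Schinzel and Sierpi\'nski \cite{SS58}. \medskip

\noindent{\bf Schinzel--Sierpi\'nski Conjecture.} {\em Every positive
rational has infinitely many representations in each of the forms
$\frac{p+1}{q+1}$ and $\frac{p-1}{q-1}$, with $p$ and $q$ prime.} \medskip

This is a problem of twin prime type. For the rational $2$ it asserts that
there are infinitely many Sophie Germain primes. Conroy \cite{Co01} found a
representation $\frac{p+1}{q+1}$ for each positive integer below $10^9$.
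Elliott \cite[Conjecture 2]{El94} put forward the following weaker
statement. \medskip

\noindent{\bf Bounded Product Conjecture.} {\em There is a $k$ such that
every positive rational has the form $\prod_{j=1}^k (p_j+1)^{\pm 1}$, with
the $p_j$ prime.} \medskip

It is equivalent to the assertion that the group $\Gamma$ generated by the
shifted primes contains every positive rational, see \cite{El94}. Elliott
\cite{El95} proved that $\Gamma$ has index at most $3$, and that the integers
of the form $\frac{p+1}{q+1}$ have positive lower density. Explicit bounds
for the number of factors needed within $\Gamma$, well above three, go back
to Berrizbeitia and Elliott \cite{BE98}.

The parity obstruction to showing that the index is $1$ was recently
overcome by the determinant method of OpenAI \cite{OA26}, which builds on
Helfgott and Radziwi\l\l\ \cite{HR21} and Pilatte \cite{Pi23}. With it L\"u,
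Wang and Wu \cite{LWW26} proved that $\mu(p+2)$ has mean value zero, Lichtman
\cite{Li26} gave a rate, and Hughes \cite[Theorem 3]{Hu26} treated every
bounded multiplicative function on shifted primes. One expects the triviality
of the quotient by $\Gamma$ to follow from the last result, and we make no
claim of novelty for that statement alone. Such an argument does not reach
three factors, which is our main result. Here and below $h$ denotes either
$1$ or $-1$.

\begin{theorem}\label{th1}
Every positive rational $r$ has infinitely many representations
$$
r = \frac{(p+h)(q+h)}{s+h}, \qquad p,\ q,\ s \mbox{ prime}.
$$
Indeed, for each $r$, all primes $p$ outside a set of relative density zero
occur in such a representation.
\end{theorem}

Thus the bounded product conjecture holds with $k=3$. The case $r=h=1$ says
that for almost every prime $p$ there is a prime $q$ for which $pq+p+q$ is
prime. For two factors we raise positive density to full density.

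\begin{theorem}\label{th2}
As $Y \to \infty$, uniformly for integers $1 \le b \le Y$, all but $o(Y)$ of
the positive integers $n \le Y$ satisfy
$$
\frac{n}{b} = \frac{p+h}{q+h} \qquad \mbox{for some primes } p,\ q.
$$
In particular almost all positive integers are quotients of two shifted
primes.
\end{theorem}

To represent $n/b$ we seek an $m$ for which $nm-h$ and $bm-h$ are both prime.
We take $m$ so large that $n$ is only a power of $\log m$, and regard the
large prime factors of $n$ as forming a multiplier $d$. The main work is a
bilinear estimate for sums over $dm-h$. The closest earlier estimate is that
of Hughes \cite[Theorem 12 and \S10]{Hu26}. There the coefficient of $d$ is
multiplicative and the primes of $d$ lie in widely separated ranges, which
yields prime pairs on average over $d$. We need to weight $d$ by the
indicator function of a set of exceptions. So we allow arbitrary
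coefficients, and primes of arbitrary relative sizes. We use the determinant
method, but prove all that is needed from it. The standard results quoted
without a reference may be found in \cite{IK04}.

In \S2 we split the basic quadratic form in two and estimate its major arc
part. The other part is treated in \S3. In \S4 we produce prime pairs for all
but a power-saving set of multipliers, and \S5 deduces the two theorems.

\section{Multipliers}

We write $n \sim N$ for $N < n \le 2N$, $\ee(x) = \exp(2\pi i x)$, and
$\|x\|$ for the distance from a real number $x$ to $\ZZ$. In \S\S2--4 a
constant $K$ is fixed, implied constants may depend on $K$, and $X$ is large.
Put
$$
L = \log X, \qquad Q = L^{12}, \qquad y = Q^{1000}, \qquad
W = \exp(\sqrt{L}).
$$
An integer is {\em rough} if it has no prime factor $\le W$. Let $1_W$ be the
indicator function of the rough integers, and let $\mu_W = \mu 1_W$.

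A {\em multiplier set} is a set
$\sD = \{p_1 \cdots p_k : p_i \in \sP_i\}$, in which the $\sP_i$ are pairwise
disjoint sets of primes, $\sP_i \subset (Y_i, 2Y_i]$, and
$$
k \ge 10^4, \qquad y \le Y_1 \le \dots \le Y_k, \qquad
D := Y_1 \cdots Y_k \le L^K .
$$
Then $k \le K$, $\sD \subset (D, 2^kD]$ and $|\sD| \le D$. Each $d \in \sD$
shares a prime with only $O(D/y)$ members of $\sD$.

Let $M, N \ge X^{1/5}$ with $MN \asymp X$. Let $c_d$ $(d \in \sD)$,
$\alpha_a$ $(a \sim M)$ and $\beta_b$ $(b \sim N)$ be real numbers of
absolute value at most $1$, with $\alpha$ and $\beta$ supported on rough
integers. Put $\gamma = \alpha * \beta$, so that $\sum \gamma_n^2 \ll XL^3$.
For a function $\kappa$ on $\ZZ$ define
\begin{equation}\label{eqB}
\sB(\kappa) = \sum_{\substack{d,d' \in \sD \\ (d,d')=1}} c_d c_{d'}
\sum_{n,n'} \gamma_n \gamma_{n'}\, \kappa\big(d(n+h) - d'(n'+h)\big).
\end{equation}
Cauchy's inequality will lead us to $\sB(\delta)$, where $\delta$ is the
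indicator function of $0$. We compare $\delta$ with a function built from the
major arcs. Fix a smooth even real function $\psi$, supported in $[-1,1]$,
with $\int \psi = 1$. Set $H = D/Q^2$ and
$$
\phi(x) = \frac{1}{H}\, \psi\Big(\frac{x}{H}\Big) \sum_{q \le Q}\
\sum_{\substack{r \bmod q \\ (r,q)=1}} \ee\Big(\frac{rx}{q}\Big),
\qquad \kappa = \delta - \phi .
$$
From now on $\kappa$ denotes this function. It is real and even, it vanishes
outside $[-D,D]$, and
\begin{equation}\label{eqphi}
|\phi(x)| \ll Q^4/D, \qquad \sum_x |\kappa(x)| \ll Q^2 .
\end{equation}
Let $\widehat\kappa(\theta) = \sum_x \kappa(x)\ee(-\theta x)$. Poisson
summation gives
$\widehat\kappa(\theta) = 1 - \sum \widehat\psi(H(\theta - r/q))$, summed
over all reduced fractions with $q \le Q$. These fractions are
$Q^{-2}$-separated, so all but the nearest contribute $O(Q^4/H^2)$. Hence
\begin{equation}\label{eqhat}
\widehat\kappa(\theta) \ll 1, \quad \mbox{and} \quad
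\widehat\kappa(\theta) \ll Q^{-1} \ \mbox{ if } |\theta - r/q| \le Q/D
\mbox{ with } q \le Q .
\end{equation}

The form $\sB(\phi)$ is small because of cancellation in the M\"obius
function. The use of $\mu_W$ for this purpose follows \cite{LWW26}.

\begin{lemma}\label{lemmu}
Fix $B$, and let $X^{1/5} \le U \le X$. For characters $\chi$ of modulus at
most $Q$ and $|t| \le X^4$ one has
$\sum_{a \sim U} \mu_W(a)\chi(a)a^{it} \ll_B UL^{-B}$. Moreover
$$
\sum_{l \le U} \frac{\mu_W(l)}{l} \ll_B L^{-B}, \qquad
-\sum_{l \le U} \frac{\mu_W(l)\log l}{l}
= \prod_{p \le W}\Big(1 - \frac1p\Big)^{-1} + O_B(L^{-B}).
$$
\end{lemma}

\begin{proof}
We have $\mu_W(n) = \sum \mu(n/j)$, summed over the divisors $j$ of $n$ with
no prime factor above $W$. The sum of $1/j$ over all such integers is
$\prod_{p \le W}(1-1/p)^{-1} \ll L$. By Rankin's method with exponent
$1/\log W$, those with $j > X^{1/10}$ contribute
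$\ll L^{O(1)}\exp(-\sqrt{L}/10)$, and they may be discarded. For the others
we use the known estimates, valid for $X^{1/10} \le x \le X$ and every fixed
$B$,
$$
\sum_{n \sim x} \mu(n)\chi(n)n^{it} \ll xL^{-B}, \quad
\sum_{n \le x} \frac{\mu(n)}{n} \ll L^{-B}, \quad
\sum_{n \le x} \frac{\mu(n)\log n}{n} = -1 + O(L^{-B}).
$$
The first comes from the Vinogradov--Korobov region and Siegel's theorem, see
\cite[Lemma 3.9]{MSTT23}. The other two are forms of the prime number
theorem.
\end{proof}

The next lemma follows the pattern of Matom\"aki and Radziwi\l\l\
\cite{MR16}. A short Dirichlet polynomial is rarely large, and where it is
large we can use Lemma~\ref{lemmu}.

\begin{lemma}\label{lemdir}
Suppose $\alpha_a = \mu_W(a)$. Let $\chi$ have modulus at most $Q$, and put
$S_\gamma(t) = \sum \gamma_n \chi(n) n^{it}$. Let
$C(t) = \sum_{d \in \sD} c'_d d^{it}$ with complex $|c'_d| \le 1$. Then
$$
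\int_T^{T+X} |C(t)S_\gamma(t)|^2\,dt \ll
\begin{cases} D^2X^2L^3 & \mbox{for all } T, \\
D^2X^2Q^{-15} & \mbox{for } |T| \le X^3. \end{cases}
$$
\end{lemma}

\begin{proof}
The mean value theorem gives $\int_T^{T+X}|S_\gamma|^2 \ll X^2L^3$. This
proves the first bound, and also the second for the part of the integral
where $|C(t)| \le DQ^{-10}$. The rest is
$\ll D^2 \sum_{t \in \sT} |S_\gamma(t)|^2$ for some $1$-separated set
$\sT \subset [T,T+X]$ on which $|C(t)| > DQ^{-10}$.

Let $j = \lceil \log X/\log D \rceil$. The polynomial $C(t)^j$ has length at
most $(2^kD)^j$. Its coefficients are at most $(j!)^k$ in modulus, and the
sum of their moduli is at most $D^j$. The discrete mean value theorem gives
$|\sT|(DQ^{-10})^{2j} \ll L(2^kD)^j j^{kj}D^j$. Since $D \ge Q^{1000k}$,
$$
|\sT| \ll L\big((2j)^kQ^{20}\big)^j \le LQ^{2kj} \le L(XD)^{1/500}
\ll X^{1/400}.
$$
Factor $S_\gamma = S_\alpha S_\beta$ in the obvious way. The exponent pair
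$(\frac1{62},\frac{57}{62})$, see \cite{GK91}, gives
$$
\sum_{b \sim N} b^{it} \ll N/|t| + N^{61/62} \ll N/|t| + NX^{-1/310}
\qquad (1 \le |t| \le X \le N^5).
$$
By the Hal\'asz--Montgomery inequality,
$$
\sum_{t \in \sT} |S_\beta(t)|^2 \ll N \max_{t \in \sT} \sum_{t' \in \sT}
\Big| \sum_{b \sim N} b^{i(t-t')} \Big| \ll N^2L .
$$
Finally $S_\alpha(t) \ll MQ^{-8}$ on $\sT$, by Lemma~\ref{lemmu}.
\end{proof}

\begin{lemma}\label{lemmajor}
If $\alpha_a = \mu_W(a)$ then $\sB(\phi) \ll XD/Q$.
\end{lemma}

\begin{proof}
Given $d$ and $d'$, each $n$ interacts with $O(1)$ values of $n'$, and
conversely. So the inner sum in (\ref{eqB}) is $\ll Q^4XL^3/D$, and we may
drop the condition $(d,d')=1$ at a cost of $O(Q^4XDL^3/y)$.

Write $x = d(n+h) - d'(n'+h)$. There are at most $Q^2$ fractions $r/q$ in
$\phi$. For each of them $d,n,d',n'$ are prime to $q$, and we expand
$\ee(rx/q)$ in products of four Dirichlet characters, one in each variable.
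By Parseval's identity the moduli of the coefficients have sum at most $Q^2$.
Next put
$$
x_1 = X\log\frac{dn}{d'n'}, \quad x_2 = \log\frac{n'}{X}, \quad
x_3 = \log\frac{d}{D}, \quad x_4 = \log\frac{d'}{D}.
$$
Then
$x/D = \exp(x_2+x_4)X(\exp(x_1/X)-1) + h(\exp x_3 - \exp x_4)$, and all four
variables are bounded when $\psi(x/H) \ne 0$. After inserting a fixed smooth
cutoff, $\psi(x/H)$ is a function on $\RR^4$ of bounded support whose
derivatives of order $j$ are $O(Q^{2j})$. It therefore equals
$\int \Psi(\xi)\exp(i\sum \xi_jx_j)\,d\xi$, with
$\Psi(\xi) \ll (1+|\xi|/Q^2)^{-5}$.

For fixed characters and $\xi$, the sum over $d,n,d',n'$ is a product of two
polynomials of the form $CS_\gamma$, evaluated at $X\xi_1$ and
$\xi_2 - X\xi_1$, whose coefficients do not depend on $\xi_1$. By
Lemma~\ref{lemdir} and Cauchy's inequality, the integral of its modulus over
a unit cube is $\ll D^2XL^3$, and is $\ll D^2XQ^{-15}$ if the cube meets
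$|\xi| \le X$. The sum of $\sup|\Psi|$ over all unit cubes is $\ll Q^8$, and
over the cubes in $|\xi|>X$ it is $\ll Q^{10}/X$. The total is
$\ll H^{-1}Q^4 \cdot D^2XQ^{-7} = XD/Q$.
\end{proof}

\section{The Determinant Graph}

We now show that $\sB(\kappa)$ is small for all $\alpha$ and $\beta$. By
symmetry we may suppose that $M \le N$. Writing $n = ab'$ and $n' = a'b$
exhibits $dn - d'n'$ as the determinant of the vectors $(da,b)$ and
$(d'a',b')$. The graph joining such vectors has too few edges at each vertex
to force cancellation. The remedy is to multiply both first coordinates by a
product $P_0$ of auxiliary primes, so that each vertex offers many choices of
$d$.

This construction is due to OpenAI \cite{OA26}. So are the passage to a high
moment, the model by random lines, and the restriction to vertices with
Diophantine properties; Lichtman \cite[\S2]{Li26} gives an account of them.
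We handle repeated primes by an orthogonal decomposition, which should be
compared with the tensor product argument of \cite{Hu26}.

Put
$$
J = \lceil Q^{60/k} \rceil, \qquad \ell = \lceil J^{11/10} \rceil .
$$
Then $J^k \asymp Q^{60}$, $J\log D = o(\ell)$ and $J\ell\log D \ll L^{1/5}$.
In this section we assume that $|\sP_i| \ge 2J$ for all $i$. A {\em padding}
is a squarefree product $P$ of exactly $J$ primes from each $\sP_i$. It has
$J^k$ divisors in $\sD$. For squarefree $n$ let
$\nu(n) = \prod_{p \mid n}(p+1)^{-1}$. Note that
$\sum_{p \in \sP_i}\nu(p) \le 1$.

Let $\lambda$ be a nonzero real linear form on $\ZZ^2$. A {\em state} is a
pair $v = (w,P)$, where $w \in \ZZ^2$ is primitive, $P$ is a padding, and
$\lambda(w) \sim PM$. Two states $v = (w,P)$ and $v' = (w',P')$ are
{\em adjacent} if
$$
P = P_0d, \qquad P' = P_0d', \qquad \det(w,w') = P_0t,
$$
with coprime $d,d' \in \sD$ and an integer $|t| \le 2^kD$. We keep this
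notation for every adjacent pair, and set
$$
A(v,v') = J^{-k}c_dc_{d'}\,\kappa\big(t + h(d-d')\big).
$$
For other pairs $A(v,v')=0$. The matrix $A$ is real and symmetric. Adjacent
vectors span the same line modulo each prime dividing $P_0$.

Given a state $v$, choose $w^* \in \ZZ^2$ with $\det(w,w^*)=1$. Put
$\rho = \lambda(w^*)/\lambda(w)$, which is determined modulo $1$, and
$\rho_d = (P/d)\rho$. A neighbor of $v$ has
\begin{equation}\label{eqstep}
w' = jw + P_0tw^*, \qquad
0 < j + t\rho_d = \lambda(w')/\lambda(w) \le 2^{k+1},
\end{equation}
for some integer $j$. Thus $d$, $d'$ and $t$ leave $O(1)$ choices for $v'$.
Choose a linear form $\lambda'$ with
$\det(w,w') = \lambda(w)\lambda'(w') - \lambda(w')\lambda'(w)$, and call
$\lambda'(w)/\lambda(w)$ the {\em slope} of $w$. Adjacent states have slopes
differing by $O(1/(P_0DM^2))$.

Call $v$ {\em good} if, for all divisors $d, \tilde d \in \sD$ of $P$,
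\begin{align}
\|n\rho_d\| &> y^{-3/4} && \mbox{for } 1 \le n \le y^{1/2}, \label{G1}\\
\|n\rho_d - \tilde n\rho_{\tilde d}\| &> D^{-2/3} &&
\mbox{for } 1 \le n, \tilde n \le 2^kD^{1/4},\ \ n/d \ne \tilde n/\tilde d.
\label{G2}
\end{align}
Each inequality concerns a nonzero integer multiple of $\rho$. The bad values
of $\rho$ modulo $1$ therefore form $D^{O(J)}$ arcs, of total measure
\begin{equation}\label{eqbad}
\ll J^ky^{-1/4} + J^{2k}D^{-1/6} \ll Q^{-100}.
\end{equation}

The first lemma says that a step from a good state seldom uses primes whose
lines have been prescribed in advance.

\begin{lemma}\label{lemcount}
For every state $v$ one has $\sum_{v'}|A(v,v')|\nu(d') \ll Q^2$. Suppose
further that $v$ is good. Let $R$ be a squarefree product of at most $\ell$
primes from each $\sP_i$, with $(R,P)=1$, and let a line
$\omega_p \subset (\ZZ/p\ZZ)^2$ through the origin be given for each
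$p \mid R$. Then
$$
\sum_{v'}{}^{*}\ |A(v,v')|\,\nu(d'/g) \ll Q^{-6},
$$
where $g = (d',R)$, and the sum is over the neighbors with $g > 1$ and
$w' \in \omega_p$ for all $p \mid g$.
\end{lemma}

\begin{proof}
The first bound follows from (\ref{eqphi}) and (\ref{eqstep}). For the second
we use $|\kappa| \le |\phi| + \delta$. There are $O(\ell^k) = O(Q^{66})$
possible values of $g$, and each exceeds $y$.

To treat $\phi$, fix $d$ and $g$. The determinant of two distinct vectors
$w'$ that occur is a nonzero multiple of $P_0g$. Their slopes thus differ by
$\gg g/(P_0D^2M^2)$, and there are $O(D/g)$ such vectors. By (\ref{eqphi})
the total contribution is $\ll Q^4\sum_g 1/g \ll Q^{70}/y$.

For $\delta$ we have $t = h(d'-d)$. If $p \mid g$ then
$w' \equiv jw - hPw^* \pmod p$. Since $p \nmid P$, the condition
$w' \in \omega_p$ confines $j$ to at most one class modulo $p$, and this
class is independent of $d$ and $d'$. So there is one integer $j_0$ such that
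$j \equiv j_0 \pmod g$ in every term. By (\ref{eqstep}),
$|hj + d'\rho_d - P\rho| \le 2^{k+1}$. With $\xi = P\rho - hj_0$ this gives
\begin{equation}\label{eqwindow}
\Big\| \frac{d'}{g_1}\rho_d - \frac{\xi}{g_1} \Big\| \le \frac{2^{k+1}}{g_1}
\qquad \mbox{for every } g_1 \mid g.
\end{equation}

Suppose that $g \ne d'$, and fix $d$ and $g$. The integers $n = d'/g$ lie in
an interval $(Z,2^kZ]$ with $Z \ge y$. By (\ref{eqwindow}) with $g_1=g$, any
two of them satisfy $\|(n-\tilde n)\rho_d\| \le 2^{k+2}/y$. They are
therefore $y^{1/2}$-separated, by (\ref{G1}), and $\sum\nu(n) \ll y^{-1/2}$.
These terms contribute $\ll Q^{66}y^{-1/2}$.

Suppose finally that $g = d'$. Write $d' = ng_1$, where $n$ is the product of
the primes of $d'$ in the sets $\sP_i$ with $i \le k/4$. Then
$n \le 2^kD^{1/4}$ and $g_1 \ge D^{3/4}$. If two pairs $(d,n)$ and
$(\tilde d,\tilde n)$ occur with the same $g_1$, then (\ref{eqwindow}) and
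(\ref{G2}) force $n/d = \tilde n/\tilde d$. Both fractions are reduced, so
the pairs coincide. There are at most $\ell^{4k/5}$ values of $g_1$, and
these terms contribute $\ll J^{-k}\ell^{4k/5} \ll J^{-0.12k} \ll Q^{-6}$.
\end{proof}

The cancellation comes from the next lemma, in which no divisibility
condition is imposed on the states.

\begin{lemma}\label{lemfree}
For finitely supported real functions $F$ and $G$ on the good states,
$$
\Big| \sum_{v,v'} A(v,v')\nu(P_0dd')F(v)G(v') \Big| \ll \frac{1}{Q}
\Big(\sum_v \nu(P)F(v)^2\Big)^{1/2}\Big(\sum_v \nu(P)G(v)^2\Big)^{1/2}.
$$
\end{lemma}

\begin{proof}
Each padding has $J^k$ factorizations $P_0d$, and $\nu(d) \le 1/D$. By
Cauchy's inequality it is enough to fix $P_0$ and prove that the matrix
$$
1_{(d,d')=1}\ \kappa\big(\det(w,w')/P_0 + h(d-d')\big)
$$
has norm $O(D/Q)$. Its indices are the pairs $(w,d)$ with $(w,P_0d)$ a good
state, and $\kappa$ is zero off $\ZZ$. The entries with $(d,d')>1$ would have
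absolute row and column sums $\ll Q^2D/y$, so we may omit the factor
$1_{(d,d')=1}$.

Sort the vectors by their lines modulo the primes of $P_0$, and by their
slopes into intervals of length $1/(P_0DM^2)$. Each class interacts with
$O(1)$ classes, so it suffices to work on the union of two interacting
classes. Fix an index $(w,d)$ there. Every vector in the union has the form
$jw + P_0tw^*$ with $t \ll D$ and $j + t\rho_d \ll 1$. The lattice
$$
\{(t,\ D(j+t\rho_d)) : j,t \in \ZZ\} \subset \RR^2
$$
has covolume $D$, and by (\ref{G1}) it has no nonzero vector shorter than
$Q$. In a reduced basis our vectors thus have integer coordinates
$|x_1| \le R_1$, $|x_2| \le R_2$, where
$$
R_1R_2 \ll D, \qquad 1 \le R_1, R_2 \ll D/Q .
$$
In these coordinates $\det/P_0$ becomes $\pm(x_1x_2' - x_2x_1')$.

Insert $\kappa(x) = \int_0^1 \widehat\kappa(\theta)\ee(\theta x)\,d\theta$,
and apply Parseval's identity in $d$ and in $d'$. The matrix
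$\ee(\theta(x_1x_2' - x_2x_1'))$ is a tensor product, so the norm we seek is
at most $\sup_\theta |\widehat\kappa(\theta)|\,\|E_\theta\|^2$, where
$E_\theta = (\ee(\theta x_1x_2))_{|x_1| \le R_1,\, |x_2| \le R_2}$. Choose a
reduced fraction with $q \le D/Q$ and $|\theta - r/q| \le Q/(qD)$. If
$q \le Q$, use (\ref{eqhat}) and $\|E_\theta\|^2 \ll D$. If $q > Q$, note
that the points $\theta x_1$ are $1/(2q)$-separated modulo $1$ in any block
of $\lceil q/2 \rceil$ consecutive $x_1$. The large sieve then gives
$\|E_\theta\|^2 \ll (R_1/q + 1)(R_2 + q) \ll D/Q$.
\end{proof}

Now let $\omega = (\omega_p)$ be a family of lines through the origin, one in
$(\ZZ/p\ZZ)^2$ for each $p \in \bigcup \sP_i$. A state $(w,P)$ is
{\em present} if $w \in \omega_p$ for all $p \mid P$. Let $A_\omega$ be
obtained from $A$ by setting to zero the rows and columns of all states that
are bad or absent. Let $1_v$ be the indicator function of a state $v$.

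\begin{lemma}\label{lemrandom}
Let the $\omega_p$ be independent and uniformly distributed. There is a
constant $C_0 = C_0(K)$ such that, for every $\lambda$ and every state $v$,
$$
\EE\big(\|A_\omega^\ell 1_v\|_2^2 \ \big|\ v \mbox{ is present}\big)
\le (C_0/Q)^{2\ell}.
$$
\end{lemma}

\begin{proof}
Let $\chi_v(\omega)$ indicate that $v$ is present, so $\EE\chi_v = \nu(P)$.
Consider finitely supported families $F = (F_v)$, indexed by the good states,
where $F_v$ is a real function of the lines $\omega_p$ with $p \nmid P$.
Write $\chi F$ for the random vector $(\chi_vF_v)$, and put
$$
\|F\|^2 = \EE\|\chi F\|_2^2 = \sum_v \nu(P)\,\EE F_v^2 .
$$
Say that $F$ has {\em degree} at most $n$ if each $F_v$ is a sum of functions
that each depend on at most $n$ lines from every $\sP_i$.

For adjacent states let $F_{v,v'}$ be $F_v$ with $\omega_p$ set equal to the
line of $w'$ for each $p \mid d'$. Then $A_\omega(\chi F) = \chi F'$, where
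$$
F'_{v'} = \sum_v A(v,v')\,F_{v,v'} \prod_{p \mid d} 1_{w \in \omega_p}.
$$
The degree of $F'$ exceeds that of $F$ by at most one. We start from a family
of degree zero, so it suffices to prove that
$\EE\langle A_\omega \chi F, \chi G\rangle \ll Q^{-1}\|F\|\,\|G\|$ whenever
$F$ and $G$ have degree at most $\ell$. Taking $G=F'$ then gives
$\|F'\| \ll Q^{-1}\|F\|$, which we apply $\ell$ times. We have
\begin{equation}\label{eqform}
\EE\langle A_\omega \chi F, \chi G\rangle
= \sum_{v,v'} A(v,v')\,\nu(P_0dd')\ \EE(F_{v,v'}G_{v',v}).
\end{equation}

Write $F_{v,v'} = \bar F_{v,v'} + \Delta_{v,v'}$, where $\bar F_{v,v'}$ is
the average of $F_v$ over the lines $\omega_p$ with $p \mid d'$. Split
$G_{v',v}$ likewise, averaging over $p \mid d$. Since $F_v$ does not involve
the primes of $d$, nor $G_{v'}$ those of $d'$,
$$
\EE(\bar F_{v,v'}\bar G_{v',v}) = \EE(F_vG_{v'}).
$$
Applying Lemma~\ref{lemfree} for each $\omega$ shows that these products
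contribute $\ll Q^{-1}\|F\|\,\|G\|$ to (\ref{eqform}).

For the other products we use the Hoeffding decomposition \cite{Ho48},
$F_v = \sum_R F_{v,R}$. Here $F_{v,R}$ depends only on the lines $\omega_p$
with $p \mid R$, and has mean zero in each of them. Only integers $R$ as in
Lemma~\ref{lemcount} occur, and $\EE F_v^2 = \sum_R \EE F_{v,R}^2$. The
function $\Delta_{v,v'}$ comes from the terms with $g = (d',R) > 1$. There
are fewer than $2^k$ values of $g$. The terms with a given $g$ remain
orthogonal once the lines at the primes of $g$ are fixed. Therefore
$$
\nu(d')\,\EE\Delta_{v,v'}^2 \le 2^k \sum_{R:\ g = (d',R) > 1} \nu(d'/g)\
\EE\Big(F_{v,R}^2 \prod_{p \mid g} 1_{w' \in \omega_p}\Big).
$$
Multiply by $\nu(P)|A(v,v')|$, sum over $v'$ inside the expectation by
Lemma~\ref{lemcount}, and then sum over $v$. With
$\pi(v,v') = |A(v,v')|\nu(P_0dd')$ we obtain
$$
\sum_{v,v'} \pi(v,v')\,\EE\Delta_{v,v'}^2 \ll Q^{-6}\|F\|^2, \qquad
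\sum_{v,v'} \pi(v,v')\,\EE\bar F_{v,v'}^2 \ll Q^{2}\|F\|^2,
$$
the second bound coming from the first part of that lemma. The same bounds
hold for $G$. By Cauchy's inequality the remaining products contribute
$\ll Q^{-2}\|F\|\,\|G\|$ to (\ref{eqform}).
\end{proof}

The {\em arithmetic graph} is the case in which $\lambda(u,b) = u$ and each
$\omega_p$ is the line $u \equiv 0 \pmod p$. Seen from a typical vertex it
looks like the random graph, and this gives the estimate we want.

\begin{lemma}\label{lemminor}
One has $\sB(\kappa) \ll XD/Q$.
\end{lemma}

\begin{proof}
For a present state $v$ define two nonnegative quantities,
$$
\Phi_1(v) = \|A_\omega^\ell 1_v\|_2^2, \qquad
\Phi_2(v) = 1_{v\ \mathrm{bad}} \sum_{v'\ \mathrm{present}} |A(v,v')| .
$$
Fix a padding $P$ and a rough $a \sim M$, and put $u = Pa$. \medskip

{\em Claim. In the arithmetic graph, summing over the states $v=((u,b),P)$
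with $b \sim N$ and $(b,u)=1$, one has}
\begin{equation}\label{eqclaim}
\sum_b \Phi_1(v) \ll N(C_0/Q)^{2\ell}, \qquad
\sum_b \Phi_2(v) \ll NQ^{-98}.
\end{equation}

To prove the claim take $w = (u,b)$ and $w^* = (u^*,b^*)$ with
$0 \le u^* < u$. Then $bu^* \equiv -1 \pmod u$ and $\rho = u^*/u$. Use
coordinates $z = (z_1,z_2)$ in the basis $w, w^*$. The state $v$ becomes
$((1,0),P)$, and
$$
\lambda(z) = u(z_1 + \rho z_2), \qquad
\omega_p = \{z : uz_1 + u^*z_2 \equiv 0 \ (\bmod\ p)\}.
$$
If $p \mid P$ this is the line of $(1,0)$. Otherwise $p \nmid u$, and as
$u^*$ runs modulo $p$ it runs once through the other $p$ lines.

All paddings lie between $D^J$ and $(2^kD)^J$. By the bound on slopes, a
state within $2\ell$ steps of $v$ has $|z_2| \le D^{O(J)}$, and hence
$|z_1| \le D^{O(J)}$. Such states thus come from a list of $D^{O(J)}$ pairs
$(z,P')$ that does not depend on $\rho \in [0,1)$. Given one pair, the $\rho$
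for which it is a state form an interval. On this interval its own parameter
$\lambda(z^*)/\lambda(z)$ is monotone in $\rho$, with derivative
$(z_1+\rho z_2)^{-2} \le D^{O(J)}$. So the $\rho$ for which it is good form
$D^{O(J)}$ intervals.

Expanding over walks, we see that each $\Phi_i$ is a sum of
$D^{O(J\ell)} = X^{o(1)}$ terms. Each is a constant of modulus at most $1$,
times the indicator that $\rho$ lies in some interval $I$, times the
indicator of some conditions $z \in \omega_p$. These conditions, if they can
be met, place $u^*$ in one class modulo an integer $q$ prime to $u$. Thus
$u^*$ is confined to an arithmetic progression in $[0,u)$ with difference $q$
and $u|I|/q + O(1)$ terms. Complete this progression and the interval
$b \sim N$ modulo $u$, and apply Weil's bound
$|S(r,r';u)| \le \tau(u)(r,r',u)^{1/2}u^{1/2}$ for Kloosterman sums. The
number of $b$ counted by our term is found to be
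$$
\frac{\varphi(u)}{u}\,\frac{N|I|}{q}
+ O_\epsilon\Big(\Big(1 + \frac{N}{u}\Big)u^{1/2+\epsilon}\Big).
$$
The error is $O(NX^{-1/20})$, because $X^{1/5} \le u \le NX^{o(1)}$. It
follows that
$$
\sum_b \Phi_i(v) = \frac{\varphi(u)}{u}N\int_0^1 \EE'\Phi_i\,d\rho
+ O(NX^{-1/30}).
$$
Here $\EE'$ refers to independent uniform lines, conditioned on $v$ being
present and on $(1,0) \notin \omega_p$ for all $p \nmid P$. The latter event
has probability $\gg 1$, and $\Phi_i \ge 0$, so we may drop it in an upper
bound. Lemma~\ref{lemrandom} now gives the first part of (\ref{eqclaim}),
since $X^{-1/30} \le Q^{-2\ell}$. The second part follows from (\ref{eqbad})
and the first bound of Lemma~\ref{lemcount}. This proves the claim. \medskip

Define $f((u,b),P) = \alpha_{u/P}\beta_b$ on the present states of the
arithmetic graph. In a nonzero term of (\ref{eqB}) write $n = ab'$ and
$n' = a'b$. Then $t = dab' - d'a'b$ satisfies $|t| \le 2^kD < W$. Also
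$t \ne 0$, since $d \nmid d'a'b$. The rough integers $(a,b)$ and $(a',b')$
divide $t$, so both equal $1$. Hence $(P_0da,b)$ and $(P_0d'a',b')$ are
primitive for every choice of $P_0$. We conclude that
$$
\sum_{v,v'} A(v,v')f(v)f(v') = J^{-k}\Pi_0\,\sB(\kappa), \qquad
\Pi_0 = \prod_i \binom{|\sP_i|-2}{J-1}.
$$
The number of paddings is $\Pi = \prod_i \binom{|\sP_i|}{J}$, and
$J^k\Pi/\Pi_0 \le 2^kD$. So it remains to show that the left side is
$O(\Pi X/Q)$.

By (\ref{eqclaim}) the terms with a bad state contribute $O(\Pi XQ^{-98})$.
The others give $\langle f, A_\omega f\rangle$, and $\|f\|_2^2 \ll \Pi X$.
Only $D^{O(J)}$ states lie within $\ell$ steps of any given one. In
particular $A_\omega$ is a bounded self-adjoint operator, and Cauchy's
inequality with (\ref{eqclaim}) gives
$$
\|A_\omega^\ell f\|_2^2 \le D^{O(J)} \sum_{f(v) \ne 0} \Phi_1(v)
\le D^{O(J)}\,\Pi X (C_0/Q)^{2\ell}.
$$
H\"older's inequality for the spectral measure of $f$ now yields
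$$
|\langle f, A_\omega f\rangle|
\le \|f\|_2^{2-1/\ell}\,\|A_\omega^\ell f\|_2^{1/\ell}
\ll D^{O(J/\ell)}\,\Pi X/Q \ll \Pi X/Q . \qedhere
$$
\end{proof}

\section{Prime Pairs}

We detect the primes $dm-h$ by Vaughan's identity. The work of \S\S2--3
supplies the Type II estimate.

\begin{lemma}\label{lemII}
Let $\sD$ be a multiplier set, let $c$, $\beta$ be as in \S2, and let
$\alpha_a = \mu_W(a)$ for $a \sim M$. For any real $\xi_m$ with
$|\xi_m| \le 1$,
$$
\sum_{d \in \sD}\sum_m c_d\,\xi_m\,\gamma_{dm-h} \ll XL^{-6}.
$$
\end{lemma}

\begin{proof}
Only $m \ll X/D$ occur. By Shiu's bound \cite{Sh80} for $\tau^2$ in
arithmetic progressions, $\sum_m \gamma_{dm-h}^2 \ll XL^3/D$ for each $d$. If
some $|\sP_i| < 2J$, then $|\sD| \ll JD/y$ and the lemma follows at once.
Otherwise Cauchy's inequality bounds the square of the sum by
$$
\ll \frac{X}{D}\sum_{d,d'} c_dc_{d'} \sum_m \gamma_{d'm-h}\gamma_{dm-h}.
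$$
The pairs with $(d,d')>1$ contribute $O(XDL^3/y)$ to the triple sum. The
coprime pairs contribute $\sB(\delta)$, because $d(n+h) = d'(n'+h)$ then
means that $n+h = d'm$ and $n'+h = dm$ for some $m$. By
Lemmas~\ref{lemmajor} and~\ref{lemminor},
$\sB(\delta) = \sB(\phi) + \sB(\kappa) \ll XDL^{-12}$.
\end{proof}

Let $U$ be the power of $2$ with $U \sim X^{0.22}$. For $n > U$ Vaughan's
identity reads $\Lambda(n) = \Lambda^\sharp(n) + \Lambda^\flat(n)$, where
$$
\Lambda^\sharp = \mu_{\le U} * \log - \mu_{\le U} * \Lambda_{\le U} * 1,
\qquad \Lambda^\flat = \mu_{>U} * \Lambda_{>U} * 1 .
$$
The Type I part is large for every individual multiplier.

\begin{lemma}\label{lemI}
Let $b$ and $c$ be distinct positive integers, both at most $L^{K+2}$, and
let $XL^{-K-1} \le x \le X$. Then
$$
\sum_{m \sim x} \Lambda(bm-h)\,(1_W\Lambda^\sharp)(cm-h) \gg x .
$$
\end{lemma}

\begin{proof}
The condition $l \mid cm-h$ is impossible unless $(l,c)=1$. In that case it
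places $bm-h$ in one class modulo $bl$, which is reduced exactly when
$(l,b-c)=1$. Put $g(l) = \varphi(b)/\varphi(bl)$ if $(l,c(b-c))=1$, and
$g(l)=0$ otherwise. The Bombieri--Vinogradov theorem gives, for each fixed
$B$,
$$
\sum_{l \le X^{0.47}} \max_I \Big|
\sum_{\substack{m \in I \\ l \mid cm-h}} \Lambda(bm-h)
- \frac{b}{\varphi(b)}\,g(l)|I| \Big| \ll xL^{-B},
$$
where $I$ runs over subintervals of $(x,2x]$. The function $g$ is
multiplicative and $g(p) \le 1/(p-1)$. Also $g(2) \le \frac12$, since one of
$b$, $c$, $b-c$ is even. Hence
$$
V := \frac{b}{\varphi(b)} \prod_{p \le W}(1 - g(p)) \gg \frac{1}{\log W}.
$$
For rough $l \le U^2$ we have $g(l) = 1/\varphi(l) = (1+O(L/W))/l$. The
fundamental lemma of the sieve, with level $X^{0.02}$, has relative error
$O(\exp(-0.02\sqrt L))$ for the primes up to $W$. It gives
$$
\sum_{\substack{l \le U^2 \\ l\ \mathrm{rough}}} \max_I \Big|
\sum_{\substack{m \in I \\ l \mid cm-h}} \Lambda(bm-h)1_W(cm-h)
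- \frac{V|I|}{l} \Big| \ll xL^{-10}.
$$
The coefficients of $\mu_{\le U} * \Lambda_{\le U}$ are $O(L)$. By partial
summation the sum in the lemma is therefore
$$
V\int_x^{2x} \sum_{l \le U} \frac{\mu_W(l)}{l}
\Big( \log\frac{ct-h}{l} - \sum_{j \le U}\frac{\Lambda(j)1_W(j)}{j} \Big)
\,dt + O(xL^{-9}).
$$
By Lemma~\ref{lemmu} the integrand is
$\prod_{p \le W}(1-1/p)^{-1} + o(1) \gg \log W$.
\end{proof}

Call an integer $d$ {\em $z$-admissible} if it is squarefree and has at least
$10^4$ prime factors, all of them greater than $z^{13000}$.

\begin{theorem}\label{thpairs}
Fix $K$, and let $z$ be large. Let $a \le z$ and $b \le z^K$ be positive
integers, and let $Y \le z^K$. For all but $O_K(Y/z)$ of the $z$-admissible
$d \le Y$ there is a positive integer $m$ such that $adm-h$ and $bm-h$ are
both prime.
\end{theorem}

\begin{proof}
Take $X = \exp z$, so that $L = z$, and let $\sE$ be the set of exceptional
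$d$. By Dirichlet's theorem $ad \ne b$ for $d \in \sE$. We first show that
\begin{equation}\label{eqE}
|\sE \cap \sD| \ll D/z^2
\end{equation}
for every multiplier set $\sD$. Put $x = X/(aD)$, and consider
$$
\sum_{d \in \sE \cap \sD}\ \sum_{m \sim x}
\Lambda(bm-h)\,(1_W\Lambda)(adm-h).
$$
In each nonzero term one of the two arguments is a proper prime power, so the
sum is $O(X^{2/3})$. By Lemma~\ref{lemI}, $\Lambda^\sharp$ contributes
$\gg x|\sE \cap \sD|$.

Since $1_W$ is completely multiplicative, $1_W\Lambda^\flat$ is the
convolution of $\mu_W1_{>U}$ with $1_W(\Lambda_{>U} * 1)$. The second factor
is supported above $U$ and lies between $0$ and $\log$. Split both factors
dyadically. Only $O(L)$ pairs of ranges occur, and they have $M,N \ge U$ and
$MN \asymp X$. To each pair apply Lemma~\ref{lemII}, with $c$ the indicator
function of $\sE$ and $\beta$ the second factor divided by $2L$. We take
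$\xi_{am} = \Lambda(bm-h)/(2L)$ for $m \sim x$, and $\xi = 0$ elsewhere. Thus
$\Lambda^\flat$ contributes $O(XL^{-3})$. It follows that
$|\sE \cap \sD| \ll aDL^{-3}$, which gives (\ref{eqE}).

Now consider the members of $\sE$ with exactly $k$ prime factors, where
$10^4 \le k \le K$. A random coloring shows that the primes can be given $k$
colors so that a proportion at least $k^{-k}$ of these members have one prime
of each color. Splitting the range of each prime dyadically covers them by
$O((\log z)^k)$ multiplier sets with $D \le Y$. Hence
$|\sE| \ll (\log z)^KY/z^2 \ll Y/z$.
\end{proof}

\section{Completion of Proofs}

A typical integer is not admissible, since it has small prime factors.
However the sequence of its prime factors has a long gap somewhere, and we may
choose $z$ to suit the gap. The same is true of a typical shifted prime. Let
$\sN(Y)$ denote either the set of positive integers up to $Y$, or the set of
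numbers $p+h \le Y$.

\begin{lemma}\label{lemgap}
For each $\eta > 0$ there are positive constants $\delta_1,\dots,\delta_T$
with the following property. For large $Y$, all but a proportion $\eta$ of the
$n \in \sN(Y)$ can be written as $n = n_0d$, where $n_0 \le z^{1/2}$ and $d$
is $z$-admissible, for one of the values $z = Y^{\delta_j}$.
\end{lemma}

\begin{proof}
We use the Kubilius model \cite{Ku64}. Let $e_p \ge 0$ be independent random
integers. The probability that $e_p \ge i$ is taken to be $p^{-i}$ in the
first case and $1/\varphi(p^i)$ in the second. For small $\epsilon > 0$, the
$Y^\epsilon$-smooth part of a random $n \in \sN(Y)$ is within total variation
distance $O(\epsilon) + o(1)$ of $\prod_{p \le Y^\epsilon} p^{e_p}$. To see
this, apply the fundamental lemma with level $Y^{1/10}$ to each possible
smooth part $m \le Y^{1/10}$. It gives the model probability of $m$, with
relative error $O(\exp(-1/(10\epsilon)))$, plus a remainder. The remainders
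have sum $o(1)$, by the Bombieri--Vinogradov theorem in the second case. The
model gives mass $O(\epsilon)$ to $m > Y^{1/10}$, by Markov's inequality
applied to $\log m$.

Let $\theta > 0$ be small, and put $w_j = Y^{\epsilon^2\theta^j}$ for
$0 \le j \le T$. We work in the model. The number of primes in
$(w_0,Y^\epsilon]$ with $e_p>0$ has mean $\log(1/\epsilon) + o(1)$, and
variance no larger than its mean. So it is at least $10^4$ with probability
tending to $1$ as $\epsilon \to 0$.

By Mertens' theorem each interval $(w_j,w_{j-1}]$ has no prime with $e_p>0$
with probability $\theta + o(1)$, and these events are independent. One of
them occurs, except with probability $(1-\theta)^T + o(1)$. Take the least
such $j$, and put $z = w_{j-1}^{1/13000}$. The event that $j$ is chosen is
independent of $n_0 = \prod_{p \le w_j}p^{e_p}$, and
$\EE\log n_0 \ll \log w_j \ll \theta\log z$. Hence $n_0 > z^{1/2}$ with
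probability $O(\theta)$.

Choose $\epsilon$ and $\theta$ small and then $T$ large, so that all these
losses total less than $\eta/2$. Finally, only $O(Y/w_T) = o(|\sN(Y)|)$
integers up to $Y$ are divisible by the square of a prime exceeding $w_T$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{th1} and \ref{th2}]
Fix a positive integer $a_0$ and $\eta>0$, and let $1 \le b \le Y$. For each
$z = Y^{\delta_j}$ of Lemma~\ref{lemgap} and each $n_0 \le z^{1/2}$, apply
Theorem~\ref{thpairs} with $a = a_0n_0$ and $K = 1/\delta_j$. The exceptional
$d$ account for $O(\sum_j Y^{1-\delta_j/2}) = o(|\sN(Y)|)$ values of
$n = n_0d$. Since $\eta$ is arbitrary, all but $o(|\sN(Y)|)$ of the
$n \in \sN(Y)$ admit an $m$ and primes $s$, $q$ with
$$
a_0nm = s+h, \qquad bm = q+h,
$$
and the bound is uniform in $b$. With $a_0=1$ and $\sN(Y)$ the set of all
positive integers up to $Y$, this is Theorem~\ref{th2}.

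For Theorem~\ref{th1} write $r = b/a_0$, and let $\sN(Y)$ be the set of
shifted primes. For almost every prime $p$, the choice $n = p+h$ gives
$$
\frac{(p+h)(q+h)}{s+h} = \frac{n \cdot bm}{a_0nm} = r . \qedhere
$$
\end{proof}

\section{Concluding Remarks}

The proof is ineffective, because it relies on Siegel's theorem. The
numerical constants were chosen for convenience. The primes produced are very
large: in Theorem~\ref{th1}, $\log q$ and $\log s$ are about a small power of
$p$.

The full Schinzel--Sierpi\'nski conjecture remains open. The bilinear estimate
averages over multipliers, so it cannot single out one of them, and it needs
multipliers with many large prime factors. A third shifted prime removes both
difficulties, since it can itself be chosen to supply the multiplier.

\begin{thebibliography}{99}

\bibitem{BE98}
P. Berrizbeitia and P. D. T. A. Elliott, {\em On products of shifted primes},
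Ramanujan J. {\bf 2} (1998), 219--223.

\bibitem{Co01}
M. M. Conroy, {\em A sequence related to a conjecture of Schinzel},
J. Integer Seq. {\bf 4} (2001), Article 01.1.7.

\bibitem{El94}
P. D. T. A. Elliott, {\em The multiplicative group of rationals generated by
the shifted primes}, RIMS K\^oky\^uroku {\bf 886} (1994).

\bibitem{El95}
P. D. T. A. Elliott, {\em The multiplicative group of rationals generated by
the shifted primes, I}, J. Reine Angew. Math. {\bf 463} (1995), 169--216.

\bibitem{GK91}
S. W. Graham and G. Kolesnik, {\em Van der Corput's Method of Exponential
Sums}, Cambridge University Press, Cambridge 1991.

\bibitem{HR21}
H. A. Helfgott and M. Radziwi\l\l, {\em Expansion, divisibility and parity},
arXiv:2103.06853.

\bibitem{Ho48}
W. Hoeffding, {\em A class of statistics with asymptotically normal
distribution}, Ann. Math. Statist. {\bf 19} (1948), 293--325.

\bibitem{Hu26}
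S. D. Hughes, {\em Two-point Chowla and multiplicative functions at shifted
primes}, arXiv:2612.15815.

\bibitem{IK04}
H. Iwaniec and E. Kowalski, {\em Analytic Number Theory}, Amer. Math. Soc.,
Providence 2004.

\bibitem{Ku64}
J. Kubilius, {\em Probabilistic Methods in the Theory of Numbers},
Amer. Math. Soc., Providence 1964.

\bibitem{Li26}
J. D. Lichtman, {\em Improved bounds for the binary Chowla conjecture},
arXiv:2611.28392.

\bibitem{LWW26}
G. L\"u, Z. Wang and J. Wu, {\em On the Hardy--Littlewood--Chowla
conjecture}, arXiv:2610.20242.

\bibitem{MR16}
K. Matom\"aki and M. Radziwi\l\l, {\em Multiplicative functions in short
intervals}, Ann. of Math. {\bf 183} (2016), 1015--1056.

\bibitem{MSTT23}
K. Matom\"aki, X. Shao, T. Tao and J. Ter\"av\"ainen, {\em Higher uniformity
of arithmetic functions in short intervals I. All intervals}, Forum Math. Pi
{\bf 11} (2023), e29.

\bibitem{OA26}
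OpenAI, {\em The Poisson--Dirichlet law for prime predecessors}, preprint,
2026, {\tt github.com/openai/math}.

\bibitem{Pi23}
C. Pilatte, {\em Improved bounds for the two-point logarithmic Chowla
conjecture}, arXiv:2310.19357.

\bibitem{SS58}
A. Schinzel and W. Sierpi\'nski, {\em Sur certaines hypoth\`eses concernant
les nombres premiers}, Acta Arith. {\bf 4} (1958), 185--208.

\bibitem{Sh80}
P. Shiu, {\em A Brun--Titchmarsh theorem for multiplicative functions},
J. Reine Angew. Math. {\bf 313} (1980), 161--170.

\end{thebibliography}
\end{document}
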